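# The Nirenberg problem with continuous curvature and the level sets of the harmonic extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence and multiplicity of solutions to
$$P_nu+(n-1)!=Ke^{nu}\quad\text{on }S^n,\qquad n\ge1,$$
when $K$ is only continuous and may change sign. For $n=1$ this is the nonlocal Liouville equation, and for $n=2$ it is Nirenberg's problem. Let $\tilde K$ be the harmonic extension of $K$ to the hyperbolic ball. We obtain one solution for each component of $\{\tilde K>0\}$ beyond the first, and one for each merger, inside the ball, of components of a set $\{\tilde K>s\}$ with $s>0$. No symmetry, non-degeneracy, flatness or smallness is assumed. In particular, every continuous function on $S^1$ with positive mean and vanishing first moments is the boundary curvature of a conformal immersion of the disk. The same moment conditions suffice for rotationally symmetric functions on $S^n$. The proof replaces the usual expansion of the energy near a bubble by a maximum principle.

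## 1 Introduction

A main purpose of the compactness theory of Liouville equations is to decide which functions are curvatures of conformal metrics. In dimension 1, Da Lio, Martinazzi and Rivière [DMR] and Da Lio and Martinazzi [DM] have analysed blow-up for curvatures which have neither a sign nor derivatives. Here we study the existence problem, in every dimension, for curvatures which are merely continuous.

We begin with the classical picture. The metric $e^{2u}g_{S^2}$ has Gauss curvature $K$ exactly when $-\Delta_{S^2}u+1=Ke^{2u}$, and Nirenberg asked which functions $K$ arise in this way. This is the case $n=2$ of the prescribed $Q$-curvature equation
$$P_nu+(n-1)!=Ke^{nu}\quad\text{on }S^n,\tag{1}$$
where $P_n$ is the conformally covariant operator of order $n$ described in the appendix. For $n=1$ it reads
$$(-\Delta)^{\frac12}u+1=Ke^u\quad\text{on }S^1.\tag{2}$$
By [DMR], the solutions of (2) are the functions $\log|\Phi'|$, where $\Phi:\bar D^2\to\mathbb C$ is a holomorphic immersion whose boundary curve has curvature $K(z)$ at $\Phi(z)$. Stereographic projection turns them into solutions of the equation $(-\Delta)^{1/2}u=Ke^u$ in $\mathbb R$ studied in [DM].

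By a solution we mean a weak solution in $H^{n/2}(S^n)$. It belongs to $W^{n,p}$ for all $p<\infty$, and it is smooth when $K$ is. Integrating (1) shows that $K$ must be positive somewhere. Kazdan and Warner [KW] found further obstructions, and Moser [M] proved that on $S^2$ there are no further obstructions if $K$ is even. Without symmetry the basic result is the following.

**Theorem 1.1 (Chang–Yang [CY1, CY2]).** *Let $K$ be a smooth positive Morse function on $S^2$ with $\Delta K\neq0$ at its critical points. Let $p$ be the number of its local maxima and $q$ the number of its saddle points with $\Delta K<0$. If $p\ne q+1$, then (1) has a solution.*

Related results, some for sign-changing $K$, are in [CD, Ha, CL1, CGY, XY]. For $n=1$ see [CL2, R], and for higher dimensions [WX, Br, MS]. As far as we know, all earlier criteria which are not perturbative and do not use symmetry impose conditions on the critical points of $K$, such as those of Theorem 1.1 or flatness conditions as in [Li]. These conditions determine the energy of a concentrating bubble from a Taylor expansion of $K$.

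What remains of this theory when $K$ has no Taylor expansion, or a completely degenerate one? Our answer is in terms of a linear object. Give the open unit ball $B\subset\mathbb R^{n+1}$ its hyperbolic metric, and take all integrals over $S^n$ with respect to the invariant probability measure. The harmonic extension of $K\in C^0(S^n)$ is
$$\tilde K(w)=\int Kp_w,\qquad p_w(x)=\Big(\frac{1-|w|^2}{|x-w|^2}\Big)^n .$$
For $n=1$ this is the usual Poisson integral.

For $s\ge0$ let $D_s=\{w\in B:\tilde K(w)>s\}$, and let $\mathcal L_s$ be the space of locally constant real functions on $D_s$. Let $\mathcal T_0\subset\mathcal L_0$ consist of the constants. For $s>0$ let $\mathcal T_s\subset\mathcal L_s$ consist of the restrictions of locally constant functions on $\{w\in B:\tilde K\ge s\}$. Put
$$m_s=\dim(\mathcal L_s/\mathcal T_s),\qquad m(K)=\sum_{s\ge0}m_s\in\{0,1,\dots,\infty\}.$$
If $K$ is positive somewhere, $m_0+1$ is the number of components of $D_0$. For $s>0$ the number $m_s$ counts mergers at level $s$ inside the ball. When $D_s$ has finitely many components, $m_s$ is their number minus the number of components of $\{w\in B:\tilde K\ge s\}$.

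**Theorem 1.2.** *For every $n\ge1$ and every $K\in C^0(S^n)$, equation (1) has at least $m(K)$ distinct solutions. In particular it is solvable in each of the following cases:*

1. *the set $\{\tilde K>0\}$ is disconnected;*
2. *for some $s>0$, two components of $\{\tilde K>s\}$ have a common boundary point in $B$.*

This is a counterpart, for arbitrary continuous functions, of the mountain-pass case $p>q+1$ of Theorem 1.1. The solutions are counted without multiplicity and without any genericity assumption.

The criterion is sufficient but not necessary. For $n\ge2$ it says nothing about critical points of $\tilde K$ at which no components merge. On the other hand, continuity cannot be weakened to boundedness, and $\{\tilde K>0\}$ cannot be replaced by $\{K>0\}$. Examples are given at the end of Section 4.

Case 1 can often be checked by inspection. Let $x^*$ be the reflection of $x$ in an equator.

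**Corollary 1.3.** *Let $K\in C^0(S^n)$ be positive somewhere in each of the two open hemispheres, and let $K(x)+K(x^*)\le0$ for all $x$. Then (1) has a solution.*

Indeed $\tilde K\le0$ on the equatorial ball, so $D_0$ is disconnected.

On the circle every critical point of $\tilde K$ in $D_0$ is a merger, and we obtain the following.

**Theorem 1.4.** *Let $K\in C^0(S^1)$ be positive somewhere. Let $\beta$ be the number of components of $\{\tilde K>0\}$, and let $\mu$ be the number of zeros of $\partial_z\tilde K$ in this set, counted with multiplicity. Then (2) has at least $\beta-1+\mu$ solutions. In particular, if*
$$\int K>0,\qquad\int Ke^{ij\theta}=0\quad\text{for }j=1,\dots,k,$$
*then $K$ is the boundary curvature of at least $k$ holomorphic immersions of the disk, no two of which differ by a rigid motion of the plane.*

For smooth positive $K$ with $\nabla\tilde K\ne0$ on $S^1$, existence is known from [CL2, R]. Solutions for small perturbations of a constant are constructed in [BCFP], and the role of $\tilde K$ in locating blow-up appears in [JLMR].

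For rotationally symmetric $K$ on $S^2$, existence is known under non-degeneracy assumptions [XY, ChL]. We need no such assumption.

**Theorem 1.5.** *Let $n\ge2$ and let $K\in C^0(S^n)$ depend only on $x_{n+1}$. If $\{\tilde K>0\}$ contains a critical point of $\tilde K$, then (1) has a solution. This holds in particular if $\int K>0$ and $\int Kx_{n+1}=0$.*

Finally, the description of (2) by holomorphic immersions gives an upper bound for a dense class of curvatures. For this class the problem turns out to be algebraic. (A different integrable structure of the equation on the line is used in [AL].)

**Theorem 1.6.** *Let $K=\sum_{|j|\le d}K_je^{ij\theta}$ be a real trigonometric polynomial of degree $d\ge2$. The solutions of (2) are exactly the functions $u=-2\log|g|$, where $g=\sum g_kz^k$ is a polynomial of degree $d$ without zeros in $\bar D^2$ such that*
$$K_j=\sum_{k=0}^{d-j}(1-j-2k)\,g_{k+j}\,\bar g_k,\qquad j=0,\dots,d.\tag{3}$$
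*There are at most $\binom{2d}{d}$ solutions. If $d=2$ and $K>0$, there is one solution when $|K_1|<2|K_2|$ and none otherwise, so the bound of Theorem 1.4 is attained.*

The proof of Theorem 1.2 uses the variational framework of Chang–Yang [CY1] and Chen–Ding [CD], in which $\tilde K(w)$ is the value of the functional at the bubble centred at $w$. The same function governs the perturbative theory [CY3, AGP]. Near concentrated bubbles a standard reduction gives a function $\tilde K+\Psi$. Non-degeneracy assumptions serve to make $\Psi$ negligible, whereas for continuous $K$ it can dominate the variation of $\tilde K$.

The new point is that $\Psi$ need not be negligible. It is non-negative, and it satisfies $\Delta\Psi\ge c\Psi$ wherever it could create an additional component of a superlevel set. The maximum principle then keeps such components away from infinity.

## 2 From the Liouville equation to the harmonic extension of the curvature

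If $K$ is a positive constant there are infinitely many solutions, and if $K\le0$ then $m(K)=0$. In Sections 2 and 3 we therefore assume that $K$ is non-constant and positive somewhere. We write $f=\tilde K$. By the strong maximum principle and analyticity, $f$ has no local extremum in $B$. The symbols $\nabla,\Delta,d$ on $B$ refer to the hyperbolic metric, and $|\cdot|_2$ is the norm of $L^2(S^n)$.

Let $v_\ell$ be the component of $v$ in the spherical harmonics of degree $\ell$. The operator $A=P_n/n!$ acts on it by the factor
$$a_\ell=\frac{\ell(\ell+1)\cdots(\ell+n-1)}{n!},\qquad a_0=0,\quad a_1=1,\quad a_2=n+1.$$
Let $H=H^{n/2}(S^n)/\mathbb R$, with the Hilbert norm $\|v\|^2=\int vAv$. Set
$$S(v)=\frac12\|v\|^2+\int v,\qquad E_K(v)=e^{-S(v)}\int Ke^v .$$
We write $E=E_K$ and $G_t=\{v\in H:E(v)>t\}$.

By Beckner's inequality (14), $E\le\max K$. The same inequality shows that $E_h$ is smooth on $H$ for $h\in L^2$, and that on bounded sets each of its derivatives is bounded by $C|h|_2$. A critical point with $E(v)>0$ satisfies
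$$Av+1=\frac{Ke^v}{\int Ke^v}.\tag{4}$$
After the normalization $\int Ke^v=(n-1)!$, the function $u=v/n$ solves (1). This is a bijection between critical points of positive level and solutions.

A Möbius transformation $\phi$ acts on $\bar B$, and it acts on $H$ by the affine isometry $T_\phi v=v\circ\phi+\log J_\phi$, where $J_\phi$ is its Jacobian on $S^n$. The *bubbles* are the functions $z_w=\log p_w$, $w\in B$. The facts recalled in the appendix give
$$E_{K\circ\phi}(T_\phi v)=E_K(v),\qquad T_\phi z_w=z_{\phi^{-1}(w)},\qquad E(z_w)=f(w).\tag{5}$$
We denote by $\phi_w$ the hyperbolic translation taking $0$ to $w$.

We have $z_0=0$, and $\|z_w\|^2=-2\int z_w\to\infty$ as $|w|\to1$. By (5), $\|z_w-z_{w'}\|$ is a continuous function of $d(w,w')$ which vanishes only at $0$ and tends to infinity with $d(w,w')$. Thus the bubbles form a submanifold $Z\subset H$, and every $v\in H$ has a nearest point in $Z$. Let $\nu_w$ be the normal space of $Z$ at $z_w$. The tangent space at $0$ is spanned by $x_1,\dots,x_{n+1}$, so $\nu_0$ is the closed span of the harmonics of degree at least 2.

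The first lemma is the usual description of the loss of compactness. It needs only the continuity of $K$.

**Lemma 2.1.** *Suppose $E(v_k)\to t>0$ and $\|E'(v_k)\|\to0$. Then, along a subsequence, either $v_k$ converges to a critical point, or $\|v_k-z_{w_k}\|\to0$ for points $w_k\to b\in S^n$ with $K(b)=t$.*

**Proof.** Choose $w_k$ so that $\hat v_k=T_{\phi_{w_k}}v_k$ satisfies $\int xe^{\hat v_k}=0$, and normalize $\int\hat v_k=0$. By (5), $S(\hat v_k)-\log\int e^{\hat v_k}$ is bounded above. By Lemma A.1 we may assume that $\hat v_k\rightharpoonup\hat v$ in $H$, and hence $e^{\hat v_k}\to e^{\hat v}$ in every $L^p$, $p<\infty$.

We may also assume that $w_k\to b\in\bar B$. Then $K_k=K\circ\phi_{w_k}$ converges boundedly almost everywhere. Its limit is $K\circ\phi_b$ if $b\in B$, and the constant $K(b)$ if $b\in S^n$. Moreover $\int K_ke^{\hat v_k}\ge t/2$ for large $k$, and
$$A\hat v_k+1=\frac{K_ke^{\hat v_k}}{\int K_ke^{\hat v_k}}+o(1)\quad\text{in }H^{-n/2}.$$
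So $\hat v_k\to\hat v$ strongly. If $b\in B$ we obtain the first alternative.

If $b\in S^n$, then $\hat v$ solves (4) with constant curvature, so it is a bubble. Since $\int xe^{\hat v}=0$, it is $z_0=0$. Hence $\|v_k-z_{w_k}\|=\|\hat v_k\|\to0$ and $t=K(b)$. $\square$

The second lemma allows us to count solutions without genericity. Its choice of test functions goes back to Hersch [He].

**Lemma 2.2.** *Every critical point of level $t>0$ has a neighbourhood which meets at most two components of $G_t$.*

**Proof.** Let $v$ be the critical point. By (5) we may assume that $0$ is a nearest point of $Z$, so that $v\in\nu_0$. Then $\rho=1+Av$ satisfies $\int\rho=1$ and $\int\rho x_i=0$. By (4), the Hessian of $\log E$ at $v$ is
$$q(\xi)=\int\rho\xi^2-\Big(\int\rho\xi\Big)^2-\|\xi\|^2,$$
and $\sum_iq(x_i)=0$. If $q\le0$, then every $x_i$ lies in the kernel of $q$, which means that $\rho x_i=x_i$. Then $\rho=1$, and $v$ and $K$ are constant. This is excluded, so $E''(v)[\xi,\xi]>0$ for some $\xi$.

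Fix a small $\sigma_0>0$. For $v'$ near $v$ the function $\sigma\mapsto E(v'+\sigma\xi)$ is strictly convex on $[-\sigma_0,\sigma_0]$, so it increases from $\sigma=0$ in at least one direction. Thus every $v'\in G_t$ close to $v$ is joined in $G_t$ to one of the points $v'\pm\sigma_0\xi$, and hence to one of the points $v\pm\sigma_0\xi\in G_t$. $\square$

## 3 Superlevel sets near the bubbles and proof of Theorem 1.2

Fix $0\le s<t$. For $w\in B$ put $h^w=K\circ\phi_w-t$ and $\varepsilon(w)=|h^w|_2$. The function $\varepsilon^2$ is the harmonic extension of $(K-t)^2$. Hence $\varepsilon$ is positive in $B$, extends continuously by $|K-t|$ to $S^n$, and satisfies $|f-t|\le\varepsilon$.

The main step is the following statement. Near the bubbles at which compactness fails, every component of $G_t$ is already visible on $Z$.

**Proposition 3.1.** *There is $\delta>0$ such that the following holds whenever $\varepsilon(w)<\delta$. The point $w$ lies in a component $U$ of $D_s$, and:*

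1. *every $w'$ with $\|z_{w'}-z_w\|<2\delta$ lies in $U$;*
2. *every $v\in G_t$ with $\|v-z_w\|<\delta$ can be joined in $G_t$ to a bubble $z_{w'}$ with $w'\in U$.*

### 3.1 The reduced energy

Define
$$N(w)^2=\sum_{\ell\ge0}\frac{|h^w_\ell|_2^2}{1+a_\ell},\qquad N_*(w)^2=\sum_{\ell\le2}|h^w_\ell|_2^2,\qquad\Psi_0(w)=\frac1{2t}\sum_{\ell\ge2}\frac{|h^w_\ell|_2^2}{a_\ell-1}.$$
Thus $N$ is an $H^{-n/2}$-norm of $h^w$, and $0<N\le\varepsilon$. These quantities do not change if $\phi_w$ is replaced by another Möbius map taking $0$ to $w$, so estimates for them need only be checked at $w=0$. The constants $c,C>0$ below depend only on $n$ and $t$. We have
$$\varepsilon(w')\le C\varepsilon(w),\qquad N(w')\le CN(w)\qquad\text{if }d(w,w')\le1,\tag{6}$$
$$\sum_{j\le3}|\nabla^j(f-t)|\le CN,\qquad N_*\le C\sum_{j\le2}|\nabla^j(f-t)|.\tag{7}$$
Indeed a compact family of Möbius maps acts boundedly on $L^2$ and on $H^{-n/2}$, which gives (6). For (7), note that $f(w)-t=\int h^0p_w$. The kernel is smooth, and the coefficients of
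$$p_w=1+2n\,w\cdot x+2n\big((n+1)(w\cdot x)^2-|w|^2\big)+O(|w|^3)$$
span the harmonics of degree at most 2.

**Lemma 3.2.** *There are $\varepsilon_0,\delta_0>0$ such that, for $w\in V=\{w\in B:\varepsilon(w)<\varepsilon_0\}$, the function $\xi\mapsto E(z_w+\xi)$ is strictly concave on $\{\xi\in\nu_w:\|\xi\|<\delta_0\}$. It has a maximum point $\xi(w)$ there, which depends smoothly on $w$. Write the maximum as $M=f+\Psi$. Then $\Psi\ge0$, and in $V$*
$$\sum_{j\le2}|\nabla^j\Psi_0|\le CN^2,\qquad\sum_{j\le2}|\nabla^j(\Psi-\Psi_0)|\le C\varepsilon N^2.\tag{8}$$

**Proof.** By (5) it suffices to work near $w=0$. Write $K=t+h$, $\varepsilon=\varepsilon(0)$ and $N=N(0)$. For $\xi\in\nu_0$ we have
$$-E_1''(0)[\xi,\xi]=\sum_{\ell\ge2}(a_\ell-1)|\xi_\ell|_2^2\ge\frac12\|\xi\|^2.\tag{9}$$
Since $E=tE_1+E_h$, strict concavity follows when $\varepsilon_0$ and $\delta_0$ are small.

For $w$ in a fixed small neighbourhood of $0$, the orthogonal projection $\Pi_w:\nu_0\to\nu_w$ is an isomorphism depending smoothly on $w$. In this proof $O(\alpha)$ denotes a function of $w$ whose $C^2$-norm on that neighbourhood is at most $C\alpha$. As $E_1'(z_w)=0$, Taylor's formula gives, for $\xi\in\nu_0$,
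$$E(z_w+\Pi_w\xi)=f(w)+\langle g(w),\xi\rangle-\frac t2\langle L(w)\xi,\xi\rangle+R(w,\xi)[\xi,\xi],\tag{10}$$
where
$$\langle L(w)\xi,\xi\rangle=-E_1''(z_w)[\Pi_w\xi,\Pi_w\xi],\qquad\langle g(w),\xi\rangle=\int hp_w\Pi_w\xi-\int hp_w\int p_w\Pi_w\xi .$$
The operator $L(w)$ is uniformly positive by (9). The map $R$ has bounded derivatives of every order, and $R(\cdot,0)=O(\varepsilon)$ because it comes from $E_h''$. Multiplication by $p_w$ is a smooth family of bounded operators on $H^{n/2}$, so $g=O(N)$.

The equation for a critical point in $\xi$ has the form
$$\xi=t^{-1}L^{-1}g+R_1(w,\xi)\xi,$$
where $R_1$ has the same two properties as $R$. For small $\varepsilon_0$ the contraction principle gives a smooth solution with $\|\xi\|\le CN$. Differentiating the equation twice in $w$ gives $\xi=O(N)$. Since $N\le\varepsilon$, it follows that $\xi=t^{-1}L^{-1}g+O(\varepsilon N)$. By concavity this solution gives the maximum point, and (10) yields
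$$\Psi=\frac1{2t}\langle L^{-1}g,g\rangle+O(\varepsilon N^2).$$
The first term on the right is $O(N^2)$. It is the maximum over $\eta\in\nu_w$ of $E'(z_w)\eta+\frac t2E_1''(z_w)[\eta,\eta]$, and so it equals $\Psi_0(w)$ by (5) and (9). Finally $\Psi\ge0$, because $\xi=0$ is a competitor. $\square$

**Lemma 3.3.** *Both $\Psi_0$ and $\Delta\Psi_0$ are bounded below by $cN^2-CN_*^2$.*

**Proof.** The claim for $\Psi_0$ is clear. Put $c_0=c_1=0$ and $c_\ell=1/(a_\ell-1)$ for $\ell\ge2$, and let $Q(h)=\sum c_\ell|h_\ell|_2^2$.

Let $X_i=\nabla_{S^n}x_i$. The flows of these fields are unit speed hyperbolic translations along the coordinate axes, and $\sum X_i^2=\Delta_{S^n}$. Hence, for smooth $h=h^0$,
$$2t\,\Delta\Psi_0(0)=2\sum_iQ(X_ih)+2Q(h,\Delta_{S^n}h).$$
The left side is a continuous quadratic form in $h\in L^2$ which is invariant under $O(n+1)$. It therefore equals $\sum d_\ell|h_\ell|_2^2$ for certain numbers $d_\ell$.

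Let $Y$ be a harmonic of degree $\ell\ge3$ with $|Y|_2=1$. Write $x_iY=Y_i^++Y_i^-$, with $Y_i^\pm$ of degree $\ell\pm1$. Applying $\Delta_{S^n}$ to this identity gives
$$X_iY=-\ell\,Y_i^++(\ell+n-1)Y_i^- .$$
From $\sum x_i^2=1$ and $\sum x_iX_i=0$ we then get
$$\sum_i|Y_i^+|_2^2=\frac{\ell+n-1}{2\ell+n-1},\qquad\sum_i|Y_i^-|_2^2=\frac{\ell}{2\ell+n-1}.$$
Consequently
$$d_\ell=\frac{2\ell(\ell+n-1)}{2\ell+n-1}\Big[\ell\,c_{\ell+1}+(\ell+n-1)c_{\ell-1}-(2\ell+n-1)c_\ell\Big].$$

The bracket vanishes if the $c_j$ are replaced by a constant. It also vanishes if they are replaced by the $a_j$, because $\ell a_{\ell+1}=(\ell+n)a_\ell$ and $(\ell+n-1)a_{\ell-1}=(\ell-1)a_\ell$. We may therefore subtract from the convex function $a\mapsto1/(a-1)$ its tangent line at $a_\ell$. Dropping the non-negative term of index $\ell-1$, we find that the bracket is at least
$$\ell\,(a_{\ell+1}-a_\ell)^2c_\ell^2c_{\ell+1}\ge\frac{n^2}{\ell}\,c_{\ell+1}.$$
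Thus $d_\ell\ge n^2c_{\ell+1}\ge c/(1+a_\ell)$ for all $\ell\ge3$, which proves the lemma. $\square$

### 3.2 A maximum principle at infinity

Decrease $\varepsilon_0$ so that $\varepsilon_0<t-s$ and $\Psi\le\varepsilon/2$ in $V$. Then $V\subset D_s$. Let $\mathcal B$ be the union of those components of the open set $\{w\in V:M(w)>t\}$ on which $f\le t$ everywhere.

**Lemma 3.4.** *The function $\varepsilon$ has a positive lower bound on $\mathcal B$.*

**Proof.** *Step 1. If $w_k\in\mathcal B$ and $\varepsilon(w_k)\to0$, then $N_*(w_k)=o(N(w_k))$.*

Move $w_k$ to $0$ by an isometry, and put $N_k=N(w_k)$. By (6), the hyperbolic unit ball lies in $V$ for large $k$. By (6) and (7), along a subsequence $(f-t)/N_k$ converges in $C^2$ on this ball to a harmonic function $F$. By (8), $(M-t)/N_k$ converges in $C^2$ to the same function. Since $f\le t<M$ at the centre, $F(0)=0$.

Suppose that $\nabla F(0)\neq0$, and take a short geodesic from $0$ in the direction of this vector. For large $k$, the function $M$ increases along it, and $f>t$ at its end. This contradicts $w_k\in\mathcal B$.

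Suppose next that $\nabla F(0)=0$ and $\nabla^2F(0)\ne0$. The Hessian is trace-free, so it has a positive eigenvalue. Take a short geodesic through $0$ in the corresponding direction. For large $k$, the function $M$ is strictly convex on it, and $f>t$ at both ends. As $M$ increases from $0$ towards one of the ends, we reach the same contradiction.

So $F$ vanishes at $0$ together with its first two derivatives, and (7) proves the claim.

*Step 2. A positive lower bound for $(t-f)/\Psi$.*

By Step 1, Lemma 3.3 and (8), there is $\varepsilon_1\in(0,\varepsilon_0)$ such that
$$\Psi\ge cN^2,\qquad|\nabla\Psi|\le C\Psi,\qquad\Delta\Psi\ge c\Psi\qquad\text{in }\Omega=\mathcal B\cap\{\varepsilon<\varepsilon_1\}.\tag{11}$$
Closures and boundaries will be taken in $B$.

In $\Omega$ we have $0\le t-f<\Psi\le\varepsilon/2$. If points of $\Omega$ converge to $b\in S^n$, it follows that $\varepsilon(b)=t-K(b)\le\varepsilon(b)/2$, so $\varepsilon(b)=0$. Therefore $\Psi$ and $t-f$ tend to zero as $|w|\to1$ in $\Omega$, and the set $\Gamma=\bar\Omega\cap\{\varepsilon=\varepsilon_1\}$ is compact.

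By (11), $\Psi>0$ on $\bar\Omega$. Set
$$\Theta=\frac{t-f}{\Psi}.$$
Then $0\le\Theta<1$ in $\Omega$. On $\partial\Omega\setminus\Gamma$ we have $M=t$, that is, $\Theta=1$.

Moreover $\Theta>0$ on $\Gamma$. Otherwise some point of $\Gamma$ would satisfy $f=t<M$. It would belong to $\mathcal B$, and so it would be a local maximum of $f$.

Hence $\Theta\ge\theta$ on $\partial\Omega$ for some $\theta>0$. The function $\theta\Psi-(t-f)$ is subharmonic in $\Omega$, is non-positive on $\partial\Omega$, and tends to zero at infinity. By the maximum principle, $\Theta\ge\theta$ in $\Omega$.

*Step 3. The set $\Omega$ is bounded.*

Let $\mathcal D=\Delta+2\nabla\log\Psi\cdot\nabla$. Since $\Theta\Psi$ is harmonic, (11) gives
$$\mathcal D\Theta=-\Theta\,\frac{\Delta\Psi}{\Psi}\le-c\theta\quad\text{in }\Omega.$$
For $w_0\in\Omega$ let $\chi=\log\cosh d(\cdot,w_0)$. Its gradient and Laplacian are bounded, so $\mathcal D\chi\le C$. Fix $\eta>0$, independent of $w_0$, such that $\mathcal D(\Theta+\eta\chi)<0$ in $\Omega$.

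The function $\Theta+\eta\chi$ attains its minimum on $\bar\Omega$, and this minimum is at most $\Theta(w_0)<1$. It cannot be attained in $\Omega$ or on $\partial\Omega\setminus\Gamma$. So it is attained on $\Gamma$, and
$$\eta\log\cosh d(w_0,\Gamma)<1.$$
Thus $\Omega$ is relatively compact in $B$, and $\varepsilon$ has a positive lower bound on it. On $\mathcal B\setminus\Omega$ we have $\varepsilon\ge\varepsilon_1$. $\square$

**Proof of Proposition 3.1.** If $\delta$ is small, $\|z_{w'}-z_w\|<2\delta$ implies $d(w,w')\le1$. By (6), the geodesic from $w$ to $w'$ lies in $\{\varepsilon\le C\delta\}\subset V\subset D_s$. This proves the first statement.

For the second, let $z_{w_1}$ be a bubble nearest to $v$. Then $v=z_{w_1}+\xi$ with $\xi\in\nu_{w_1}$ and $\|\xi\|<\delta$. As above, $w_1\in U$ and $\varepsilon(w_1)\le C\delta$. By concavity, the segment from $v$ to $z_{w_1}+\xi(w_1)$ lies in $G_t$. In particular $M(w_1)>t$.

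For small $\delta$, Lemma 3.4 gives $w_1\notin\mathcal B$. So there is a path in $\{M>t\}\subset V$ from $w_1$ to a point $w'$ with $f(w')>t$, and $w'\in U$. The image of this path under $y\mapsto z_y+\xi(y)$ lies in $G_t$. By concavity, so does the segment from $z_{w'}+\xi(w')$ to $z_{w'}$. $\square$

### 3.3 Proof of Theorem 1.2

We may assume that (1) has finitely many solutions. Let $\mathcal K_t$ be the set of critical points of level $t>0$.

We say that $e\in\mathcal L_s$ *lifts at level* $t\ge s$ if $e(w)=e(w')$ whenever $z_w$ and $z_{w'}$ lie in the same component of $G_t$. In that case let $\hat e$ be the locally constant function on $G_t$ which satisfies $\hat e(z_w)=e(w)$ and vanishes on the components that miss $Z$. It depends linearly on $e|_{D_t}$.

Every $e$ lifts at large levels, since $G_t$ is then empty. Since paths are compact, the levels at which $e$ lifts form a closed half-line $[\tau(e),\infty)$.

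**Lemma 3.5.** *If $e\in\mathcal L_s\setminus\mathcal T_s$, then $\tau(e)>s$.*

**Proof.** Suppose that $e$ lifts at level $s$. If $s=0$, any two bubbles in $G_0$ are joined in $G_0$ by the path $\log((1-\sigma)p_w+\sigma p_{w'})$, $0\le\sigma\le1$. So $e$ is constant.

Let $s>0$, and let $w\in B$ satisfy $f(w)=s$. The bubble $z_w$ is not critical, since otherwise (4) would make $K$ constant. Hence it has a neighbourhood whose intersection with $G_s$ is connected, and $e$ is constant on $D_s$ near $w$. Also $w\in\bar D_s$, because $f$ has no local maximum. So $e$ extends to a locally constant function on $\{f\ge s\}$.

In both cases $e\in\mathcal T_s$. $\square$

**Lemma 3.6.** *Let $e\in\mathcal L_s$ lift at a level $t>s$. Suppose that each point of $\mathcal K_t$ has a neighbourhood on which $\hat e$ takes only one value. Then $\tau(e)<t$.*

**Proof.** Take $\delta$ as in Proposition 3.1. Consider the open balls of radius $\delta$ in $H$ centred at the points of $\mathcal K_t$, and those centred at the bubbles $z_w$ with $\varepsilon(w)<\delta$. After decreasing $\delta$, each ball of the first kind is disjoint from all the other balls, and $\hat e$ takes only one value on it.

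Extend $\hat e$ by that value to each ball of the first kind, and by $e(w)$ to the ball centred at $z_w$. By Proposition 3.1 these definitions agree on overlaps. We obtain a locally constant function $\hat e$ on the union $\mathcal O$ of $G_t$ and all the balls.

Let $\mathcal O'$ be the union of the concentric balls of radius $\delta/2$. By Lemma 2.1 there is $\gamma>0$ such that $\|\nabla E\|\ge\gamma$ on $\{|E-t|<\gamma\}\setminus\mathcal O'$. Let $\Xi$ be the time $\delta/2$ map of the flow
$$\dot v=\frac{\nabla E}{\sqrt{1+\|\nabla E\|^2}}.$$
Its trajectories have length less than $\delta/2$, so a trajectory which meets $\mathcal O'$ ends in $\mathcal O$. Along a trajectory which stays in $\{|E-t|<\gamma\}\setminus\mathcal O'$, the functional increases by at least a fixed amount. Therefore $\Xi(G_{t'})\subset\mathcal O$ for some $t'\in(s,t)$ with $t-t'<\delta$.

The function $\hat e\circ\Xi$ is locally constant on $G_{t'}$. It remains to show that
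$$\hat e(\Xi(z_w))=e(w)\quad\text{for }w\in D_{t'},\tag{12}$$
and it suffices to check this at one point of each component $U$ of $D_{t'}$.

If $U$ contains a point with $f>t$, then (12) holds there, because the flow preserves the components of $G_t$. Otherwise the maximum of $f$ on the closure of $U$ in $\bar B$ is attained at a point $b\in S^n$, and $t'<K(b)\le t$. Then $\varepsilon(b)<\delta$, so $U$ contains a point $w$ with $\varepsilon(w)<\delta$. At this point (12) holds because $\|\Xi(z_w)-z_w\|<\delta$.

Thus $e$ lifts at level $t'$. $\square$

**Proof of Theorem 1.2 (completed).** Choose finitely many distinct levels $s_j\ge0$ and finite-dimensional spaces $Y_j\subset\mathcal L_{s_j}$ with $Y_j\cap\mathcal T_{s_j}=\{0\}$. Let $Y=\bigoplus Y_j$. It suffices to find $\dim Y$ solutions.

For $y=(y_j)\ne0$, let $s(y)$ be the largest $s_j$ with $y_j\ne0$. Let $e_y\in\mathcal L_{s(y)}$ be the sum of the restrictions of the non-zero $y_j$ to $D_{s(y)}$. The terms with $s_j<s(y)$ belong to $\mathcal T_{s(y)}$, so $e_y$ does not. By Lemma 3.5, $\tau(e_y)>s(y)$.

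The sets
$$Y^t=\{0\}\cup\{y\neq0:\tau(e_y)\le t\}$$
form an increasing, right-continuous family of subspaces. We have $Y^0=\{0\}$, and $Y^t=Y$ for large $t$. Put $Y^{t-}=\bigcup_{t'<t}Y^{t'}$.

By Lemma 2.2, each point of $\mathcal K_t$ has a neighbourhood meeting at most two components of $G_t$. For $y\in Y^t$ take the difference of the values of $\hat e_y$ on these two components, or zero if there is only one. This defines a linear map $Y^t\to\mathbb R^{\mathcal K_t}$. By Lemma 3.6 its kernel lies in $Y^{t-}$. Hence
$$\dim Y=\sum_{t>0}\big(\dim Y^t-\dim Y^{t-}\big)\le\sum_{t>0}\#\mathcal K_t .\qquad\square$$

## 4 Curvatures on the circle and rotationally symmetric curvatures

**Proof of Theorem 1.4.** We may assume that $K$ is not constant. We have $m_0=\beta-1$. Let $w_1,\dots,w_r$ be zeros of $\partial_zf$ at the same level $s>0$, with multiplicities $\mu_j$. It suffices to prove that $m_s\ge\sum\mu_j$.

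Near $w_j$ the set $D_s$ consists of $\mu_j+1$ sectors, separated by sectors in which $f<s$. Form a graph whose vertices are the $w_j$ and the components of $D_s$. Each sector gives an edge from $w_j$ to the component containing it.

A cycle in this graph would give a Jordan curve in $\{f\ge s\}$ which passes through some $w_j$ along two different sectors. This curve would enclose points where $f<s$, contrary to the minimum principle. So the graph is a forest.

Proceeding outwards from a root in each tree, we can choose $e\in\mathcal L_s$ with arbitrarily prescribed differences between its values on the sectors at each $w_j$. This gives a surjection $\mathcal L_s\to\mathbb R^{\sum\mu_j}$ which vanishes on $\mathcal T_s$, as required.

Under the moment conditions, $f(0)>0$ and $\partial_zf$ vanishes at $0$ to order at least $k$. $\square$

**Proof of Theorem 1.5.** Again let $K$ be non-constant. Let $\Sigma$ be a two-dimensional disk through the axis, and let $\Sigma^+$ be one of its halves, including the axis. The restriction $f|_\Sigma$ has no local minimum. Every path in $B$ projects by rotation to a path in $\Sigma^+$ with the same values of $f$.

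Let $w_0\in\Sigma^+$ be a critical point of level $s>0$, and let $\ell\ge2$ be the order of vanishing of $f-s$ there. If $w_0$ is off the axis, the leading Taylor polynomial of $f|_\Sigma-s$ is a harmonic polynomial in two variables. So $f-s$ has $2\ell$ sectors of alternating sign. If $w_0$ is on the axis, the leading polynomial of $f-s$ is a zonal harmonic, and $\Sigma^+$ contains $\ell+1$ such sectors.

Two different positive sectors in $\Sigma^+$ lie in different components of $D_s$. Otherwise a Jordan curve in $\Sigma^+\cap\{f\ge s\}$ would enclose a negative sector. So Theorem 1.2 applies, unless $w_0$ lies on the axis, $\ell=2$, and $w_0$ is a strict local maximum of $f$ along the axis. We consider this remaining case.

Suppose first that $K\ge s$ at one of the poles. The minimum of $f$ on the segment from $w_0$ to that pole is attained at an interior point $w_1$, which is critical by symmetry. If $f(w_1)>0$, the preceding argument applies to $w_1$. If $f(w_1)\le0$, then $D_0$ is disconnected. Indeed, a path in $\Sigma^+\cap D_0$ from $w_0$ to a point of the axis near the pole would, together with its mirror image, surround $w_1$. This contradicts the minimum principle. In both cases Theorem 1.2 gives a solution.

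Suppose finally that $K<s$ at both poles. We maximize $E$ among rotationally symmetric functions, as in [Ho, CD]. The supremum $t$ is at least $E(z_{w_0})=s$. The gradient of $E$ at a symmetric function is symmetric, so Ekeland's principle gives a symmetric sequence as in Lemma 2.1. In the second alternative of that lemma we would have $\|z_{w_k}-z_{Rw_k}\|\to0$ for every rotation $R$ about the axis. Then $b$ would be a pole with $K(b)=t\ge s$, which is impossible. So a subsequence converges to a solution.

The moment conditions say that $f(0)>0$ and $\nabla f(0)=0$. $\square$

**Proof of Theorem 1.6.** Let $u$ be a solution, which is smooth. Let $g$ be the holomorphic function without zeros in $\bar D^2$ such that $|g|^2=e^{-u}$ on $S^1$ and $g(0)>0$. In terms of the immersion, $g=(\Phi')^{-1/2}$ up to a rotation. Since $(-\Delta)^{1/2}u=-2\operatorname{Re}(zg'/g)$, equation (2) becomes
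$$K=|g|^2-2\operatorname{Re}(zg'\bar g)=gq'-g'q\quad\text{on }S^1,\qquad q(z):=z\,\overline{g(1/\bar z)}.\tag{13}$$
The function $q$ is holomorphic in $\{|z|>1\}$ and is $O(|z|)$ at infinity.

Regard $K$ as a Laurent polynomial. By (13), $(q/g)'=K/g^2$ on $S^1$. The right side is holomorphic in the punctured disk, has a pole of order $d$ at $0$, and has zero integral over $S^1$. So it has a primitive with a pole of order $d-1$. Hence $q$ extends holomorphically to $\mathbb C\setminus\{0\}$, with a pole of order $d-1$ at $0$. It is therefore a Laurent polynomial, and $g$ is a polynomial of degree $d$. Comparing coefficients in (13) gives (3). The converse follows from the same identity.

For the upper bound, let $g$ and $q$ vary independently in the complex spans of $1,\dots,z^d$ and of $z^{1-d},\dots,z$. The condition $gq'-g'q\in\mathbb CK$ is a system of $2d$ bilinear equations on $\mathbb P^d\times\mathbb P^d$. By the bihomogeneous Bézout theorem it has at most $\binom{2d}d$ isolated solutions.

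Consider the solutions with $gq'-g'q\ne0$. For these, $g$ has degree $d$ and $q$ has a pole at $0$. So $[g]$ and $[q]$ are determined by the plane they span: $g$ is its element without a pole at $0$, and $q$ is its element which is $O(|z|)$ at infinity. After multiplication by $z^{d-1}$, this plane consists of polynomials and has Wronskian proportional to $z^{2d-2}K$. By Lemma A.2 there are finitely many such planes, so these solutions are isolated. Distinct solutions of (2) give distinct points $[g]$, and the bound follows.

For $d=2$ write $g=\sqrt\rho\,(1+az+bz^2)$ with $\rho>0$. Then (3) becomes
$$b=-\frac{K_2}\rho,\qquad\bar a=\frac{K_1}{2K_2},\qquad(1-|a|^2)\rho^2-K_0\rho-3|K_2|^2=0.$$
If $K_0>0$, the last equation has one positive root when $|a|<1$ and none otherwise. The only zero of $\partial_z\tilde K$ is $-\bar a$. So for $K>0$ and $|a|<1$, Theorem 1.4 shows that the root gives a solution. $\square$

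**Remark 4.1.** The function $K=\frac54+2\cos\theta+\cos2\theta$ is positive on exactly two disjoint arcs. It has $K_0>0$ and $|a|=1$, so (2) has no solution. Thus $\{\tilde K>0\}$ cannot be replaced by $\{K>0\}$ in Theorem 1.2.

**Remark 4.2.** The polynomial $g=(1+\frac35z)^2$ gives a solution for
$$625K=-518-1080\cos\theta-450\cos2\theta.$$
Here $\{K>0\}$ is a single arc and $\tilde K$ has no critical point in the disk, so $m(K)=0$. Thus the condition $m(K)\ge1$ is not necessary.

**Remark 4.3.** On $S^2$ let
$$K=\frac{x_1x_2}{x_1^2+x_2^2}-\frac{1+x_3}8 .$$
This function is bounded, and it is smooth away from the poles. Its extension is negative on $\{w_1=0\}$ and positive somewhere on both sides, so $D_0$ is disconnected. The first term is invariant under the flow $\phi^\sigma$ of $X_3$. By (5), for every $v$,
$$\frac{d}{d\sigma}\Big|_{\sigma=0}E(T_{\phi^\sigma}v)=\frac18e^{-S(v)}\int|X_3|^2e^v>0.$$
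This is the Kazdan–Warner obstruction, and there is no solution. So Theorem 1.2 fails for bounded functions with two points of discontinuity.

## Appendix

### A.1 The operator $P_n$

The operator $P_n=n!A$ multiplies spherical harmonics of degree $\ell$ by $\ell(\ell+1)\cdots(\ell+n-1)$. It is an elliptic pseudodifferential operator of order $n$, with $P_1=(-\Delta)^{1/2}$ and $P_2=-\Delta$. We use the following known facts.

- *Conformal covariance.* For Möbius maps $\phi$ one has $A(v\circ\phi)=J_\phi\,(Av)\circ\phi$, $A\log J_\phi+1=J_\phi$ and $S(T_\phi v)=S(v)$. Moreover $J_\phi=p_{\phi^{-1}(0)}$.
- *Beckner's inequality* [Be]. For $v\in H^{n/2}(S^n)$,
$$\log\int e^v\le S(v),\tag{14}$$
with equality for the bubbles.
- *Classification* [CY4]. Every solution of $Av+1=e^v$ is a bubble.
- *Balancing* [He]. For every $v$ there is $w\in B$ such that $\int x\exp(T_{\phi_w}v)=0$.

### A.2 Two auxiliary results

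The first is a form of Aubin's improvement of (14), see [Au]. We include the standard argument in order to cover all $n$.

**Lemma A.1.** *If $\int xe^{v_k}=0$ and $S(v_k)-\log\int e^{v_k}\le C$, then $(v_k)$ is bounded in $H$.*

**Proof.** Normalize $\int v_k=0$ and suppose that $R_k=\|v_k\|\to\infty$. Along a subsequence, $v_k/R_k\rightharpoonup y$, and $e^{v_k}/\int e^{v_k}$ converges to a probability measure with barycentre $0$. The support of this measure contains two distinct points. Choose smooth functions with $\chi_1^2+\chi_2^2=1$ and $\chi_i=1$ near the $i$-th point.

The operator $\sum\chi_iA\chi_i-A$ has order at most $n-1$. So the weakly null sequence $y_k=v_k/R_k-y$ satisfies
$$\sum_i\|\chi_iy_k\|^2=\|y_k\|^2+o(1)\le1+o(1).$$
Hence, for one index $i$ and a smooth $y'$ close to $y$, the functions $\eta_k=\chi_i(v_k/R_k-y')$ satisfy $\|\eta_k\|^2\le3/4$ along a subsequence. By (14),
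$$\int e^{v_k}\le C\int_{\{\chi_i=1\}}e^{v_k}\le Ce^{CR_k}\int e^{R_k\eta_k}\le Ce^{CR_k+\frac38R_k^2}.$$
This contradicts $\log\int e^{v_k}\ge\frac12R_k^2-C$. $\square$

**Lemma A.2 (Eisenbud–Harris [EH]).** *Given a non-zero polynomial $W$ and an integer $r$, only finitely many two-dimensional spaces of complex polynomials of degree at most $r$ have Wronskian proportional to $W$.*
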